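\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\kA}{\mathcal A}
\newcommand{\kF}{\mathcal F}
\newcommand{\kH}{\mathcal H}
\newcommand{\kK}{\mathcal K}
\newcommand{\kR}{\mathcal R}
\newcommand{\kT}{\mathcal T}
\newcommand{\kX}{\mathcal X}
\newcommand{\bV}{\mathbf V}
\newcommand{\bX}{\mathbf X}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\by}{\mathbf y}
\newcommand{\sE}{\mathsf E}
\newcommand{\sm}{\mathsf m}
\newcommand{\spp}{\mathsf p}
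\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{\bf Moderate deviations for the range of a random walk in dimension three: exact asymptotics and the law of the Swiss cheese}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the simple random walk on $\Z^3$ conditioned to visit at most $bn$ sites in $n$ steps, with $b$ below the escape probability. The logarithmic asymptotics of this event go back to van den Berg, Bolthausen and den Hollander. We show that, for every such $b$, its probability is equivalent to $C(b)\,n^{1/3}\exp(-I(b)n^{1/3})$, with an explicit constant $C(b)$. We also identify the conditioned walk, known as the \emph{Swiss cheese}. Its density with respect to an explicit Markov chain with a random center has exact order $n^{1/6}$, and its occupation measure has Gaussian fluctuations. As an application, the associated polymer is asymptotically a free walk below its critical point, and is already collapsed at the critical point.
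\newline
MSC 2020 \emph{subject classifications.} Primary 60F10; 60G50. Secondary 60K37.
\end{abstract}

\section{Introduction}

Let $(S_n)$ be the simple random walk on $\Z^3$ started at the origin, and let $\kR_n=\{S_0,\dots,S_n\}$ be its range. The ratio $|\kR_n|/n$ converges to the escape probability $\kappa$ \cite{DE}. We fix $b\in(0,\kappa)$ and set
\[
\kA_n=\{|\kR_n|\le bn\},\qquad Q_n=\pp[\ \cdot\mid\kA_n],\qquad N=n^{1/3}.
\]
Our aim is to compute $\pp[\kA_n]$ up to a factor $1+o(1)$, and to describe $Q_n$ with the same accuracy.

\paragraph{Deviations of the range.}
The subject starts with Donsker and Varadhan \cite{DV}, who considered ranges much smaller than their mean. In that regime the walk fills a ball \cite{Bo94,Sz98,Po,BC,DFSX}. Deviations on the scale of the mean were treated by van den Berg, Bolthausen and den Hollander \cite{BBH} for the Wiener sausage, and by Phetpradap \cite{Ph} for the walk. They proved that
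\begin{equation}\label{ldp}
\lim_{n\to\infty}\frac1N\log\pp[\kA_n]=-I(b),
\end{equation}
where
\begin{equation}\label{rate}
I(b)=\inf\Big\{\frac16\int|\nabla\phi|^2:\ \phi\in H^1(\R^3),\ \int\phi^2=1,\ \int\big(1-e^{-\kappa\phi^2}\big)\le b\Big\}.
\end{equation}
They read from this formula that the path folds on the scale $N$ and leaves holes of size one, like a Swiss cheese. They left open the description of the conditioned path.

\paragraph{The conditioned path.}
The first pathwise results are due to Asselah and Schapira \cite{AS17}, who showed that under $Q_n$ a positive fraction of the time is spent in a set whose capacity is comparable to that of a ball of the same volume. They refined this in \cite{AS20,AS21}. Sznitman \cite{Sz23} related the Swiss cheese to random interlacements. Walks tilted by a profile have been used to obtain lower bounds for related events \cite{Li,CN}, and have been compared locally with interlacements \cite{CN,Bou}. The sharpest result on $Q_n$ that we know of is due to Erhard and Poisat \cite{EP}. They prove that, for almost every $b$, the minimizer $\phi$ of \eqref{rate} is unique up to translation, and that the empirical measure of a skeleton of the walk is close to a translate of $\phi^2$.

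These results do not distinguish between measures that differ by a factor $e^{o(N)}$. So they do not tell where the cheese sits, how it fluctuates, or whether a property that holds with high probability for the tilted walk also holds under $Q_n$.

\paragraph{The optimal profile.}
We show in Proposition~\ref{prop-var} that for every $b$ there is exactly one positive radial minimizer $\phi$ of \eqref{rate}. There are $\theta>0$ and $\lambda\in(0,\theta\kappa)$ such that
\begin{equation}\label{EL}
H\phi=0,\qquad\text{where}\quad H=-\tfrac16\Delta+V-\lambda,\quad V=\theta\kappa\,e^{-\kappa\phi^2}.
\end{equation}
We write $H^{-1}$ for the inverse of $H$ on $\phi^\perp$, extended by $H^{-1}\phi=0$. Set
\[
A=\int\phi^2\,\partial_1^2V,\qquad \sigma^2=\la V\phi,H^{-1}V\phi\ra,\qquad B=\sqrt{\kappa V}\,\phi,\qquad
\kX=\{\phi,\,V\phi,\,\phi\,\partial_1V,\,\phi\,\partial_2V,\,\phi\,\partial_3V\}^\perp .
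\]
The second variation of \eqref{rate} is $H-2B^2$, and we will see that it is coercive on $\kX$. For $s\in[0,1]$, let $\Gamma_s$ be the inverse of the form $H-2sB^2$ restricted to $\kX$, extended by zero on $\kX^\perp$. Put
\[
\Gamma=\Gamma_0,\qquad \kK=B\Gamma B,\qquad \gamma(x)=\lim_{y\to x}\Big(\Gamma(x,y)-\frac3{2\pi|x-y|}\Big).
\]
The operator $\kK$ is Hilbert--Schmidt, with eigenvalues $k_i\in[0,1/2)$.

\paragraph{Results.}
Our first result removes the logarithm from \eqref{ldp}.

\begin{theorem}\label{theo-exact}
For every $b\in(0,\kappa)$, as $n\to\infty$,
\[
\pp\big[|\kR_n|\le bn\big]=\big(C(b)+o(1)\big)\,n^{1/3}\exp\big(-I(b)\,n^{1/3}\big),
\]
where
\begin{equation}\label{const}
C(b)=\frac{(2A)^{3/2}}{16\pi^2\sigma}\Big(\int\phi\Big)^2\exp\Big(\int B^2\gamma\Big)\prod_i\frac{e^{-k_i}}{\sqrt{1-2k_i}}\ \in(0,\infty).
\end{equation}
\end{theorem}

For $z\in\R^3$, let $\widetilde\pp_{n,z}$ be the law of the first $n$ steps of the Markov chain which starts at $0$, and jumps to a neighbor $y$ with probability proportional to $\phi(y/N-z)$. Choosing the center at random, we define the \emph{tilted walk}
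\[
\widetilde\pp_n=\int\widetilde\pp_{n,z}\,\bar\phi(z)\,dz,\qquad\text{with}\quad\bar\phi=\phi\Big/\!\int\phi .
\]

\begin{theorem}\label{theo-law}
For every $b\in(0,\kappa)$, the sequence
\[
\log\frac{dQ_n}{d\widetilde\pp_n}-\frac16\log n
\]
is tight under $Q_n$. In particular, any events whose probability under the tilted walk is $o(n^{-1/6})$ have conditional probability tending to zero.
\end{theorem}

To state the limit laws, let
\[
\mu_n=\frac1n\Big(\tfrac12\delta_{S_0/N}+\sum_{k=1}^{n-1}\delta_{S_k/N}+\tfrac12\delta_{S_n/N}\Big).
\]
Define the \emph{center} $z_n$ of the path as a minimizer of $z\mapsto\int V(x-z)\mu_n(dx)$. For a smooth function $h$ which is bounded together with its derivatives, set
\[
\kF_h(z)=\sqrt N\Big(\int h(x-z)\,\mu_n(dx)-\int h\phi^2\Big).
\]

\begin{theorem}\label{theo-clt}
For every $b\in(0,\kappa)$, under $Q_n$,
\[
\Big(z_n,\ \ \frac{S_n}N-z_n,\ \ \frac{bn-|\kR_n|}{n^{2/3}},\ \ \kF_h(z_n)\Big)
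\]
converges in law to a vector with independent components. The first two have density $\bar\phi$. The third is exponential with parameter $\theta$. The fourth is centered Gaussian with variance $2\la h\phi,\Gamma_1h\phi\ra$.
\end{theorem}

\begin{remark}
The prefactor in Theorem~\ref{theo-exact} is $N^{3/2}\cdot N^{-1/2}$. The first factor counts the distinguishable positions of the center. The second is the probability that the range of the tilted walk ends within $n^{2/3}$ of $bn$. This one scalar constraint also accounts for the factor $n^{1/6}$ in Theorem~\ref{theo-law}.
\end{remark}

\begin{remark}
We treat only dimension three, and only the volume of the range. The proof uses that Green's function is locally square integrable. This fails for $d\ge4$, where the product in \eqref{const} diverges. The proof also uses a representation by traps, which is not available for the boundary of the range studied in \cite{AS17}.
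\end{remark}

\paragraph{Sketch of our approach.}
Fix a center $z$. After a change of measure, the weight of a path is $e^{X_0}\ind\{X_0+\Phi\le0\}$, where $X_0$ is linear in $\mu_n$ and $\Phi$ is the nonlinear part of the range. We need the joint law of $X_0$ and $\Phi$ at scale one, and an exponential moment of $-\Phi$ of order larger than one.

The classical representation of the Laplace transform of the range by random traps \cite{DV,Sz98} cannot give \eqref{ldp} directly, because $I$ is not convex. It can be used locally, however. We write $e^{-s\Phi}$ as an average over traps, and we constrain only \emph{linear} functionals of the path: $X_0$, and three functionals that fix the center. Given the traps, these constraints are handled by Nagaev's spectral method \cite{Na}. They remove both the unstable direction and the translation modes.

What is left is a Laplace integral for the principal eigenvalue among about $N$ traps of size $1/N$ per unit volume. This is the regime of \cite{Kac,RT}, in which typical fluctuations were studied in \cite{Oz,FOT}. We need their exponential moments with the sharp constant. The main new step, Proposition~\ref{prop-traps}, obtains them by adding the traps one at a time, which turns the resolvent into a martingale up to a drift of order $1/N$.

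Laplace approximations for smooth functionals of empirical measures were developed in \cite{Bo86,BDT}, and a law of the center proportional to $\phi$ also appears for the mean-field polaron \cite{BKM}. The range is not a smooth functional of $\mu_n$, and the traps serve to get around this. From earlier work on $Q_n$ we use the tube property of \cite{EP}, as a starting point.

\paragraph{Application to the polymer measure.}
Consider the analogue, for the volume, of the polymer of \cite{AS17}:
\[
d\Q_n^\beta=\frac1{Z_n(\beta)}\exp\Big(-\frac\beta{n^{2/3}}\big(|\kR_n|-\E|\kR_n|\big)\Big)d\pp,
\qquad\text{and let}\quad\beta_c=\inf_{0<b<\kappa}\frac{I(b)}{\kappa-b}.
\]
At $\beta_c$ the diffusive and the collapsed phases have the same free energy, so \eqref{ldp} cannot decide between them. The prefactor does.

\begin{theorem}\label{theo-poly}
We have $0<\beta_c<\infty$, and the following holds.
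\begin{enumerate}
\item If $0\le\beta<\beta_c$, then $Z_n(\beta)\to1$, and the total variation distance between $\Q_n^\beta$ and $\pp$ tends to zero.
\item If $\beta\ge\beta_c$, equality included, then $Z_n(\beta)\ge cn^{1/3}$, and $\Q_n^\beta[|\kR_n|\le(\kappa-\eps)n]\to1$ for some $\eps>0$.
\end{enumerate}
\end{theorem}

Section~\ref{sec-prel} contains the variational problem and two localization lemmas. Section~\ref{sec-traps} deals with the traps, and Section~\ref{sec-llt} with the walk among given traps. Theorems~\ref{theo-exact}, \ref{theo-law} and \ref{theo-clt} are proved in Section~\ref{sec-main}, and Theorem~\ref{theo-poly} in Section~\ref{sec-poly}.

\section{Preliminaries}\label{sec-prel}

\subsection{Notation}
Constants $c,C$ may depend on $b$, and $n$ is always large. We write $I=I(b)$. The bracket $\la f,g\ra=\int fg$ is bilinear, and $\|\cdot\|$ is the $L^2$ norm or the operator norm. An $\eta$-cube is a cube of the grid $\eta\Z^3$, where $\eta$ is a power of $1/2$.

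Seen from a center $z$, the walk is $x_k=S_k/N-z$. It lives on $\LL=N^{-1}\Z^3-z$, and $P$ denotes its transition operator. The lattice $\LL$ depends only on the \emph{offset} $Nz$ modulo $\Z^3$, and all estimates are uniform in the offset. We give mass $N^{-3}$ to each site of $\LL$, and integrals and kernels on $\LL$ refer to this measure. Integrating over $z\in\R^3$ is then the same as integrating over $x_0\in\LL$ and averaging over the offset.

Functions on $\LL$ are viewed as step functions on $\R^3$, and lattice resolvents are extended by zero to $L^2(\R^3)$. A smooth function in a lattice expression is understood to be restricted to $\LL$. If it decays exponentially together with its derivatives, its integrals over $\LL$ and $\R^3$ differ by $O(N^{-2})$.

We use Bernstein's inequality in Hilbert space \cite{Pi,KS}. If a martingale $M$ starts at $0$, has jumps bounded by $a$, and has predictable quadratic variation bounded by $v$, then
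\begin{equation}\label{bern}
\pp\big[\sup\nolimits_t\|M_t\|\ge r\big]\le C\exp\Big(-\frac{c\,r^2}{v+ar}\Big).
\end{equation}

\subsection{The variational problem}
By \cite[Theorem 4]{BBH}, problem \eqref{rate} has a minimizer, and each minimizer is, up to sign and translation, positive, radial and strictly decreasing. As in \cite{EP}, we use a theorem of Serrin and Tang \cite[Theorem 1]{ST}. It states that $\Delta u+f(u)=0$ has at most one positive radial solution vanishing at infinity, if $f$ is $C^1$, $f\le0$ on $(0,u_0]$, $f>0$ on $(u_0,\infty)$, and $uf'(u)/f(u)$ is nonincreasing on $(u_0,\infty)$.

\begin{proposition}\label{prop-var}
The positive radial minimizer $\phi$ is unique. It satisfies $\int(1-e^{-\kappa\phi^2})=b$, and \eqref{EL} holds with $0<\lambda<\theta\kappa$. It decays exponentially, and each of its derivatives is bounded by a multiple of $\phi$. Moreover $A>0$ and $\|\kK\|<1/2$.
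\end{proposition}

\begin{proof}
Let $\phi$ be a positive radial minimizer. Lagrange's rule gives \eqref{EL} with $\theta\ge0$. Since $\Delta$ has no eigenfunction in $L^2$, we have $\theta>0$, so the constraint is saturated. Also
\begin{equation}\label{lambda}
\lambda=I+\bar V>0,\qquad\text{with}\quad\bar V=\int V\phi^2 .
\end{equation}
If $\lambda\ge\theta\kappa$, then $\phi$ is superharmonic, so $\phi\ge c/|x|$ at infinity and $\phi\notin L^2$. Hence $\lambda<\theta\kappa$. Exponential decay follows, and the bounds on the derivatives come from Harnack's inequality and interior estimates. The operator $H$ has a spectral gap above its ground state $\phi$. Finally $A=-2\int\phi\,\partial_1\phi\,\partial_1V>0$, because $\phi$ decreases and $V$ increases with $|x|$.

\emph{Uniqueness.} Write the equation as $-\frac16\Delta\phi=f(\phi)$, with $f(u)=u(\lambda-\theta\kappa e^{-\kappa u^2})$. With $t=\kappa u^2$ and $\alpha=\lambda/(\theta\kappa)<1$, we have $uf'/f=1+2t/(\alpha e^t-1)$. Since $(\alpha e^t-1)/t$ is increasing, the Serrin--Tang theorem applies. Set
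\[
\mathcal E(u)=\frac16\int|\nabla u|^2,\qquad\mathcal V(u)=\int\Big(\lambda u^2-\theta\big(1-e^{-\kappa u^2}\big)\Big).
\]
By Berestycki and Lions \cite[Theorem 2]{BL}, the dilation invariant ratio $\mathcal V/\mathcal E^3$ has a positive radial maximizer, and a dilate of it solves our equation. This dilate must be $\phi$. Pohozaev's identity gives $\mathcal V(\phi)=I/3$, so
\begin{equation}\label{BLineq}
\mathcal V(u)\le\mathcal E(u)^3/(3I^2)\qquad\text{for all }u\in H^1 .
\end{equation}
Any other positive radial minimizer of \eqref{rate} has the same values of $\mathcal E$ and $\mathcal V$. It gives equality in \eqref{BLineq}, so it solves the same equation, and equals $\phi$.

\emph{Coercivity.} Let $L=H-2B^2=-\frac16\Delta-f'(\phi)$. Expanding \eqref{BLineq} to second order at $\phi$ gives
\begin{equation}\label{Lsharp}
L+\tfrac4I\,f(\phi)\otimes f(\phi)\ge0 .
\end{equation}
As $f(\phi)=(\lambda-V)\phi$ is orthogonal to $\kX$, the form $L$ is nonnegative on $\kX$. Suppose that $u\in\kX$ and $\la u,Lu\ra=0$. Then $Lu=0$ by \eqref{Lsharp}.

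Decompose $u$ in spherical harmonics. In degree one, $\phi'$ has a fixed sign, so it is the ground state of $L$ in this sector. Hence $L$ has no kernel in higher degrees, and $u=v+a\cdot\nabla\phi$ with $v$ radial and $Lv=0$. For $v$ we use a sign-counting argument as in \cite{CGNT}. By \eqref{Lsharp}, $L$ has at most one negative eigenvalue, so by Sturm's theorem $v$ changes sign at most once. Since $V$ is strictly monotone in $|x|$, there is a constant $V_0$ such that $(V-V_0)\phi v$ has a fixed sign. Its integral vanishes, so $v=0$. Finally $\int\phi\,\partial_iV\,\partial_j\phi=-\frac A2\delta_{ij}$ forces $a=0$.

Thus $L>0$ on $\kX\setminus\{0\}$. The operator $\kK$ is compact, so $\|\kK\|=\max_{u\in\kX}\|Bu\|^2/\la u,Hu\ra<1/2$.
\end{proof}

We fix $s_0\in(1,2)$ with $2s_0\|\kK\|<1$. The operators $\Gamma_s$ are defined for all $s\le s_0$, and
\begin{equation}\label{Gammas}
\Gamma_s=\Gamma+2s\,\Gamma B(1-2s\kK)^{-1}B\Gamma .
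\end{equation}
Let $\bV=(V-\bar V,\nabla V)$, with values in $\R^4$, and $\Sigma_{ij}=\la\bV_i\phi,H^{-1}\bV_j\phi\ra$ for $0\le i,j\le3$. By symmetry and the identity $H\partial_i\phi=-\phi\,\partial_iV$,
\begin{equation}\label{Sigma}
\Sigma=\mathrm{diag}\big(\sigma^2,\tfrac A2,\tfrac A2,\tfrac A2\big),\qquad
\Gamma=H^{-1}-\sum_i\Sigma_{ii}^{-1}\,(H^{-1}\bV_i\phi)\otimes(H^{-1}\bV_i\phi).
\end{equation}

\subsection{On Green's function}
On $\LL$ we set $V_N=N^2(P\phi-\phi)/\phi$ and $H_N=N^2(1-P)+V_N$. Then
\begin{equation}\label{VN}
H_N\phi=0,\qquad V_N=V-\lambda+O(N^{-2})\quad\text{uniformly.}
\end{equation}
Fix $m\ge1+2\|\nabla\log\phi\|_\infty$, and let $\bar g(x)=e^{-m|x|}/(|x|+1/N)$. On $\LL$ we have
\begin{equation}\label{gbar}
\bar g*\phi\le C\phi,\qquad\bar g^2*\phi\le C\phi,\qquad\int\bar g^4\le CN .
\end{equation}
We fix a large constant $K$, and let $G_0=(K+H_N)^{-1}$ and $G=(K+H)^{-1}$. For a kernel $\Xi$ we define
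\[
\tn\Xi=\sup_Q\|\Xi\,\ind_Q\|_{\rm HS},
\]
where $Q$ runs over the unit cubes. If $|\Xi(x,y)|\le Ce^{-|x-y|}/|x-y|$, then cutting at distance $\tn\Xi^{-1/3}$ from the diagonal gives
\begin{equation}\label{opnorm}
\|\Xi\|\le C\,\tn\Xi^{1/2}.
\end{equation}

\begin{lemma}\label{lem-green}
If $K$ is large enough, the following holds.
\begin{enumerate}
\item[(i)] For any potential $U\ge K/2$, with Dirichlet condition on any set, the kernel of $(N^2(1-P)+U)^{-1}$ lies between $0$ and $C\bar g(x-y)$.
\item[(ii)] $\sup_x\|G_0(\cdot,x)-G(\cdot,x)\|\to0$.
\item[(iii)] $G_0(x,x)-N/\kappa$ converges uniformly to the bounded function $\gamma_K(x)=\lim_{y\to x}\big(G(x,y)-\frac3{2\pi|x-y|}\big)$.
\item[(iv)] If $|h|\le C$ and the average of $h$ on each $\varrho$-cube is at most $C\varrho$ in absolute value, then $\tn{GhG}\to0$ as $\varrho\to0$, uniformly in $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
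For (i), monotonicity reduces us to $U=K/2$ with no Dirichlet condition, and we sum the Gaussian upper bound for the heat kernel. For a constant potential, (ii) follows from the local limit theorem. The general case follows from the Neumann series in $V_N$, which converges uniformly in $N$ when $K$ is large. Let $g$ be Green's function of $\Z^3$, so that $g(0)=1/\kappa$ and $g(x)\sim3/(2\pi|x|)$. The resolvent identity reads
\[
G_0(x,x)=Ng(0)-\int Ng\big(N(x-y)\big)\,\big(K+V_N(y)\big)\,G_0(y,x)\,dy .
\]
Together with (i), (ii) and the same identity for $G$, this gives (iii). For (iv), the functions $w\mapsto G(x,w)G(w,y)$ are equicontinuous in $L^1$, so the kernel of $GhG$ tends to zero uniformly. It is also bounded by $Ce^{-|x-y|/2}$.
\end{proof}

\subsection{Localization}
Let $\mathrm d$ be the bounded Lipschitz distance between probability measures, and set
\[
\kT_z(\delta)=\big\{\mathrm d\big(\mu_n,\phi^2(\cdot-z)\big)\le\delta\big\}.
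\]
For small $\delta$, this event is empty unless $|z|\le2N^2$.

\begin{lemma}\label{lem-tube}
For every $\delta>0$, we have $Q_n\big[\bigcup_z\kT_z(\delta)\big]\to1$.
\end{lemma}

\begin{proof}
Let $\ell=\lfloor\eps N^2\rfloor$, and let $\hat\mu_n$ be the empirical measure of the points $S_{j\ell}/N$ with $j<n/\ell$. Since the minimizer is unique, the tube property of \cite[Section 1.4]{EP} applies. It states that, for every neighborhood of the orbit of $\phi^2$ in the topology of \cite{MV} and every small enough $\eps$, the orbit of $\hat\mu_n$ lies outside this neighborhood with conditional probability at most $e^{-cN}$. (The range in \cite{EP} omits $S_0$, which is immaterial by \eqref{ldp}.) As $\phi^2$ has mass one, the neighborhood can be chosen so that its elements are within $\delta/2$ of a translate of $\phi^2$.

Up to $o(1)$, the distance $\mathrm d(\mu_n,\hat\mu_n)$ is at most the average over the $N/\eps$ blocks of the minimum of $2$ and the rescaled diameter of the block. These variables are independent with mean $O(\sqrt\eps)$. By Hoeffding's inequality, $\pp[\mathrm d(\mu_n,\hat\mu_n)>\delta/2]\le e^{-(I+1)N}$ for small $\eps$, and we conclude by \eqref{ldp}.
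\end{proof}

The next lemma says that the occupation measure determines the density of unvisited sites. It plays the role of the concentration step in \cite{BBH}.

\begin{lemma}\label{lem-vacant}
For all $\varrho,R>0$ there is $\delta>0$ with the following property. Let $v$ be the indicator function of $\LL\setminus\{x_0,\dots,x_n\}$. For all $z$ and all $\varrho$-cubes $Q$,
\[
\pp\Big[\kT_z(\delta),\ \Big|\int_Q\big(v-e^{-\kappa\phi^2}\big)\Big|>\varrho^4\Big]\le e^{-RN}.
\]
\end{lemma}

\begin{proof}
Cut the time into $J=\lfloor n/\ell\rfloor$ blocks of length $\ell=\lfloor\eps N^2\rfloor$. Let $\iota_j$ be the indicator function of the set visited during block $j$, and let $v_j=\prod_{i<j}(1-\iota_i)$. Let $\chi$ be a smooth probability density supported in the ball of radius $r$, and put
\[
\alpha_j=\frac\kappa n\sum_{k\in\text{block }j}\chi(\cdot-x_k),\qquad a_j=\sum_{i<j}\alpha_i .
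\]
If $\delta$ is small given $r$, then on $\kT_z(\delta)$ we have $\|a_J-\kappa\phi^2\|_\infty\le Cr$. In particular $a_j\le\bar a:=1+\kappa\|\phi\|_\infty^2$ for all $j$.

Set $\psi=\ind_Qe^{-\kappa\phi^2}$ and $f_j=\psi v_je^{a_j\wedge\bar a}$. We have $(1-\iota_j)e^{\alpha_j}-1=\alpha_j-\iota_j+O(\alpha_j^2+\alpha_j\iota_j)$, and the error has integral at most $C_rN^{-2}$. So on $\kT_z(\delta)$,
\begin{equation}\label{telescope}
\int\psi\,v_Je^{a_J}-\int\psi=\sum_{j<J}\int f_j\,(\alpha_j-\iota_j)+o(1).
\end{equation}
The left side equals $\int_Q(v-e^{-\kappa\phi^2})+O(r)+o(1)$.

Each term of the sum is bounded by $C\eps/N$, and $f_j$ is known at the start of block $j$. By the last exit decomposition, the probability that a block visits a site is at least $\kappa$ times the expected number of visits. Since $\E|\kR_\ell|\sim\kappa\ell$, the differences add up to $o(\ell)$ over all sites. By the local limit theorem, the conditional mean of the $j$-th term is therefore at most
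\[
\frac{C\eps}N\big(\|\chi*k_\eps-k_\eps\|_{L^1}+o(1)\big)
\]
in absolute value. Here $k_\eps$ is the normalized mean occupation density of the limiting Brownian motion up to time $\eps$. By Azuma's inequality, the centered sum exceeds $\varrho^4/2$ in absolute value with probability at most $2\exp(-c\varrho^8N/\eps)$. We choose first $\eps$, then $r$, then $\delta$.
\end{proof}

\section{Random traps}\label{sec-traps}

In this section and the next, $s\in[1/2,s_0]$, and the constants are uniform in $s$. Let $\Lambda$ be the union of the unit cubes which meet $\{|x|\le4N^2\}$, and define on $\LL$
\[
q=s\theta e^{-\kappa\phi^2}\ind_\Lambda,\qquad\text{so that}\quad\kappa q=sV\ind_\Lambda .
\]

\subsection{Adding the traps one at a time}
Given $0\le p\le2\theta\ind_\Lambda$, consider a Poisson process on $\LL\times[0,1]$ with intensity $Np(x)\,dx\,dt$, and let $\bar\omega$ be its compensated measure. Let $\omega_t$ be the configuration of the points with mark at most $t$. We call the points of $\omega=\omega_1$ traps. Define
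\[
\nu_t=\frac\kappa N\,\omega_t-t\kappa q\,dx,\qquad
G_t=(K+H_N-t\kappa q)^{-1}\ \text{ with Dirichlet condition on }\omega_t .
\]
By Lemma~\ref{lem-green}, $0\le G_t(x,y)\le C\bar g(x-y)$. Put $c_t(x)=N/G_t(x,x)$ for $x\notin\omega_t$, and $c_t(x)=\kappa$ for $x\in\omega_t$. Then $c_t\le2$, since a diagonal entry of the inverse of a positive operator is at least the inverse of its diagonal entry. We set $e_t=c_t-\kappa$.

A new trap at $x$ subtracts $G_t(\cdot,x)\otimes G_t(\cdot,x)/G_t(x,x)$ from $G_t$. Between arrivals, $\partial_tG_t=G_t\,\kappa q\,G_t$. Hence
\begin{equation}\label{evol}
dG_t=-\frac1N\int c_{t-}(x)\,G_{t-}(\cdot,x)\otimes G_{t-}(\cdot,x)\,\bar\omega(dx,dt)-G_t\big(e_tp+\kappa(p-q)\big)G_t\,dt .
\end{equation}
For $x\notin\omega_t$ we have
\begin{equation}\label{eformula}
Ne_t(x)=-\kappa\,c_t(x)\big(G_t(x,x)-N/\kappa\big).
\end{equation}
Adding up the jumps of $G_t(x,x)$ and using Lemma~\ref{lem-green}(iii), we obtain for all $x$
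\begin{equation}\label{ebound}
N|e_t(x)|\le C+\frac CN\sum_{y\in\omega_t}\bar g(x-y)^2 .
\end{equation}

We say that the configuration is \emph{$\eta$-good} if, for all $t\le1$,
\begin{equation}\label{good}
|\nu_t(Q)|\le\eta^4\ \text{ for every $\eta$-cube $Q$},\qquad\text{and}\qquad\tn{G_t-G_0}\le\eta .
\end{equation}
The first condition implies that each unit cube contains at most $CN$ traps. So by \eqref{ebound},
\begin{equation}\label{eint}
\sup_{Q\text{ unit cube}}\int_Q|e_t|\le\frac CN,\qquad\int|e_t|\phi\le\frac CN .
\end{equation}
It also implies $|\la\nu_t,\chi\ra|\le C_\chi\eta$ whenever $\chi$ and $\nabla\chi$ decay exponentially.

\begin{lemma}\label{lem-good}
For every $\eta$ there is $\varrho$ such that, if $|\int_Q(p-q)|\le2\theta\varrho^4$ for all $\varrho$-cubes $Q$, then the configuration is $\eta$-good with probability at least $1-e^{-cN}$.
\end{lemma}

\begin{proof}
For $\varrho$ much smaller than $\eta$, the first condition follows from Poisson concentration and a union bound over polynomially many cubes. Let $Q$ be a unit cube, and multiply the martingale in \eqref{evol} on the right by $\ind_Q$. In Hilbert--Schmidt norm, its jumps and its quadratic variation are at most $CN^{-1}e^{-\mathrm{dist}(Q,\Lambda)}$. By \eqref{bern} and a union bound, the martingale stays below $\varrho$ in the norm $\tn\cdot$, with probability at least $1-e^{-cN}$.

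On these events, the function $h_t=e_tp+\kappa(p-q)$ satisfies the assumption of Lemma~\ref{lem-green}(iv), by \eqref{eint}. Exponential decay of the kernels gives $\tn{G_th_tG_t-Gh_tG}\le C\tn{G_t-G}$. Gronwall's lemma and Lemma~\ref{lem-green}(ii) show that $\sup_t\tn{G_t-G_0}\le\eta$ if $\varrho$ is small enough.
\end{proof}

\subsection{Exponential moments}
We now take $p=q$, and write $\mathbf P$ and $\mathbf E$ for the law of the traps and its expectation. Define
\[
F_t=KG_t\phi,\qquad D_t=F_t-\phi,\qquad J_t=K\la\phi,D_t\ra ,
\]
and omit the index $t$ when $t=1$. We have $D_0=0$, and $0\le F_t\le C\phi$ by \eqref{gbar}.

Let $M_0$ be the bounded operator equal to $K+K^2H^{-1}$ on $\phi^\perp$, with $M_0\phi=-K\phi$. Let
\[
w_i=(K+H)H^{-1}\bV_i\phi,\qquad M=M_0-\sum_i\Sigma_{ii}^{-1}\,w_i\otimes w_i .
\]
A direct computation, with \eqref{Sigma} for the last identity, gives
\begin{equation}\label{Mid}
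1+GM_0=(K+H)H^{-1},\qquad G+GM_0G=H^{-1},\qquad G+GMG=\Gamma .
\end{equation}
In particular $\gamma(x)=\gamma_K(x)+(GMG)(x,x)$, and $\kK$ is Hilbert--Schmidt. We will see in Section~\ref{sec-llt} that the weight of a trap configuration is essentially $e^Y$, where
\[
Y=N\big(J+\la\nu,\phi^2\ra+\la D,MD\ra\big).
\]
Let $\xi$ be a standard white noise on $\R^3$, and let $\xi_i$ be its coordinates along the eigenvectors of $\kK$.

\begin{proposition}\label{prop-traps}
There are $p_0>1$, $c_0>0$ and $\eta_0>0$ such that
\begin{equation}\label{expmom}
\limsup_{n\to\infty}\ \mathbf E\Big[\exp\big(p_0Y+c_0N\|D\|^2\big);\ \eta_0\text{-good}\Big]<\infty .
\end{equation}
Moreover $(Y,\sqrt ND)$ converges in law in $\R\times L^2$ to $(Y_\infty,-\sqrt s\,GB\xi)$, where
\[
Y_\infty=s\sum_ik_i(\xi_i^2-1)+s\int B^2\gamma .
\]
\end{proposition}

\begin{proof}
Given $\eps\in(0,1)$, choose a symmetric kernel $G^\eps$ of finite rank, smooth and compactly supported, such that $(G-G^\eps)(y,x)\phi(x)$ has $L^2$ norm at most $\eps$. Put $D^\eps_t=-G^\eps(\phi\nu_t)$. We will take $\eta$ small given $\eps$. Constants without an index do not depend on $\eps$.

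Let $\tau$ be the first time at which \eqref{good} fails. For $t<\tau$, we have $\|D_t\|\le C\eta^{1/2}$ by \eqref{opnorm}, and both $\|D^\eps_t\|$ and $\|D^\eps_t\|_\infty$ are at most $C_\eps\eta\le\eps$. Define
\[
U=N\sup_{t<\tau}\|D_t-D_t^\eps\|^2,\qquad U'=N\sup_{t<\tau}\|D_t^\eps\|^2 .
\]

\emph{Step 1: tails of $U$ and $U'$.} By \eqref{evol},
\[
d(D_t-D_t^\eps)=-\frac1N\int\Big(c_{t-}(x)F_{t-}(x)G_{t-}(\cdot,x)-\kappa\phi(x)G^\eps(\cdot,x)\Big)\bar\omega(dx,dt)-G_t(e_tqF_t)\,dt .
\]
Before $\tau$, the drift has norm at most $C/N$, by \eqref{eint}. The jumps have norm at most $C_\eps/N$. The quadratic variation grows at rate at most
\[
\frac CN\Big(\int e_t^2\phi^2+\|D_t\|^2+\int\phi(x)^2\,\|(G_t-G^\eps)(\cdot,x)\|^2dx\Big)\le\frac{C\eps^2}N .
\]
Since $\|D_t-D^\eps_t\|\le C_\eps\eta^{1/2}$ before $\tau$, we only need \eqref{bern} for $r\le C_\eps\eta^{1/2}$. For small $\eta$, the term $ar$ is then at most $\eps^2/N$. The same argument applies to the martingale $D^\eps_t$, whose quadratic variation is at most $C/N$. Thus for all $u>0$,
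\begin{equation}\label{Utails}
\mathbf P[U\ge u]\le Ce^{-cu/\eps^2},\qquad\mathbf P[U'\ge u]\le Ce^{-cu}.
\end{equation}

\emph{Step 2: reduction to a quadratic form.} Again by \eqref{evol},
\[
N\big(J+\la\nu,\phi^2\ra\big)=-\iint\big(c_{t-}F_{t-}^2-\kappa\phi^2\big)\,d\bar\omega+Y_1,\qquad Y_1=-N\int_0^1\!\!\int e_tqF_t^2\,dx\,dt .
\]
Write $c_tF_t^2-\kappa\phi^2=2\kappa\phi D_t^\eps+u_t$, where
\[
u_t=e_tF_t^2+2\kappa\phi(D_t-D_t^\eps)+\kappa D_t^2 .
\]
The product rule gives
\[
-2\kappa\iint\phi D^\eps_{t-}\,d\bar\omega=N\la\phi\nu,G^\eps\phi\nu\ra+Y_2,\qquad Y_2=-\frac{\kappa^2}N\sum_{x\in\omega}G^\eps(x,x)\phi(x)^2 .
\]
Therefore
\begin{equation}\label{Ydec}
Y=Y_0+Y_1+Y_2+Y_3,
\end{equation}
with
\[
Y_0=N\big\la\phi\nu,(G^\eps+G^\eps MG^\eps)\phi\nu\big\ra,\qquad
Y_3=-\iint u_{t-}\,d\bar\omega+N\big(\la D,MD\ra-\la D^\eps,MD^\eps\ra\big).
\]
On the good event, $|Y_1|\le C$ by \eqref{eint}, and $|Y_2|\le C_\eps$.

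\emph{Step 3: the remainder.} Before $\tau$ we have $|u_t|\le C$. Since $D_t$ is bounded and $|D^\eps_t|\le\eps$, we also have $D_t^4\le C(D_t-D_t^\eps)^2+C\eps^2(D^\eps_t)^2$. Hence
\begin{equation}\label{uQV}
N\int u_t^2\le CN\int e_t^2\phi^2+CU+C\eps^2U',
\end{equation}
and the first term on the right is bounded, by \eqref{eint}. For any real $k$, the process
\[
\exp\Big(2k\int_0^{t\wedge\tau}\!\!\int u\,d\bar\omega-C_kN\int_0^{t\wedge\tau}\!\!\int u^2\,dx\,dt'\Big)
\]
is a supermartingale when $C_k$ is large enough. The second part of $Y_3$ is at most $C(U/\eps+\eps U')$ in absolute value. By the Cauchy--Schwarz inequality and \eqref{Utails}, for every $k\ge1$ and every $\eps$ small enough given $k$,
\begin{equation}\label{Y3}
\limsup_n\mathbf E\big[e^{k|Y_3|};\ \eta\text{-good}\big]<\infty .
\end{equation}

\emph{Step 4: the quadratic form.} Take a basis $(\chi_j)$ of the range of $G^\eps$ which is orthonormal in $L^2(sB^2dx)$, and set $\zeta_j=\sqrt N\la\nu,\phi\chi_j\ra$. Since $\kappa^2q\phi^2=sB^2$ on $\Lambda$, the compound Poisson vector $\zeta$ has covariance tending to the identity. As $\eps\to0$, the operator $B(G^\eps+G^\eps MG^\eps)B$ converges to $\kK$, by \eqref{Mid}. So we can fix $a<1/2$, independent of $\eps$, such that $Y_0\le a|\zeta|^2$ for small $\eps$.

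On the good event $|\zeta|\le C_\eps\eta\sqrt N$. For a unit vector $\mathbf e$ and $0\le t\le\sqrt N$,
\[
\log\mathbf E\,e^{t\,\mathbf e\cdot\zeta}\le\frac{t^2}2\Big(1+o(1)+\frac{C_\eps t}{\sqrt N}\Big).
\]
Chernoff's bound along a finite net of directions gives, for small $\eta$,
\[
\mathbf P\big[|\zeta|^2\ge u,\ \eta\text{-good}\big]\le C_\eps e^{-(1-\eps)u/2}.
\]
Now choose $1<p_0<p_1<1/(2a)$, and let $k$ be conjugate to $p_1/p_0$. On the good event $N\|D\|^2\le2(U+U')$. Choose $c_0$ small given $k$, then $\eps$, then $\eta=\eta_0$. H\"older's inequality, \eqref{Utails} and \eqref{Y3} yield \eqref{expmom}.

\emph{Step 5: the limit.} By Lemma~\ref{lem-good}, the good event has probability tending to one. By \eqref{ebound} and \eqref{gbar},
\begin{equation}\label{eL2}
\mathbf E\big[(Ne_t(x))^2\big]\le C+\frac CN\int\bar g^4\le C .
\end{equation}
We claim that $\mathbf E|G_t(x,x)-G_0(x,x)|\to0$. In \eqref{evol}, the drift contributes $O(1/N)$ by \eqref{eL2}. The points within distance $r$ of $x$ contribute $O(r)$ in $L^1$, and the other points contribute a variance of at most $C_r/N$. This proves the claim.

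By \eqref{eformula} and Lemma~\ref{lem-green}(iii), $-Ne_t(x)\to\kappa^2\gamma_K(x)$ in probability, and hence in $L^1$ by \eqref{eL2}. Since $F_t\le C\phi$ and $\|D_t\|\to0$ in probability, we get $Y_1\to s\int B^2\gamma_K$ in probability.

By \eqref{eL2}, the first term on the right of \eqref{uQV} has expectation $O(1/N)$. So $Y_3$ and $\sqrt N(D-D^\eps)$ tend to zero in probability when $n\to\infty$ and then $\eps\to0$. For fixed $\eps$, the central limit theorem and the law of large numbers show that $\sqrt ND^\eps\to-\sqrt s\,G^\eps B\xi$ in law, jointly with
\[
Y_0+Y_2\ \longrightarrow\ s\big\la B\xi,(G^\eps+G^\eps MG^\eps)B\xi\big\ra-s\int B(x)^2\,G^\eps(x,x)\,dx .
\]
Let $\eps\to0$. The centered part of the last expression converges in $L^2$ to $s\sum k_i(\xi_i^2-1)$. Its mean converges to $s\int B(x)^2(GMG)(x,x)\,dx$. Adding the limit of $Y_1$, we obtain $Y_\infty$.
\end{proof}

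\section{A local limit theorem among traps}\label{sec-llt}

Let $\mu$ be the image of $\mu_n$ under $x\mapsto x-z$, that is, the occupation measure of $(x_k)$. Set
\[
\bX=(X_0,X')=N\int\bV\,d\mu\ \in\R\times\R^3 .
\]
We drop $z$ from the notation $\kF_h(z)$ and $\kT_z(\delta)$. For a trap configuration and a functional $\Psi$ of the path, define
\begin{equation}\label{defp}
\spp_\omega[\Psi]=N^2e^{N\la\nu,\phi^2\ra}\int_{|x_0|\le2N^2}\E_{x_0}\Big[\Psi\,e^{-N\int(V-\lambda-sV)\,d\mu};\ x_0,\dots,x_n\notin\omega\Big]dx_0 .
\end{equation}
All paths in this formula stay in $\Lambda$.

\subsection{The transfer operator}
Let $\mathcal W$ be a finite dimensional complex space of smooth functions $W$, bounded together with their derivatives, and such that $\int W\phi^2=0$. We assume that it contains the components of $\bV$. For $W\in\mathcal W$, let $T_W$ be the operator $d_WPd_W$ restricted to $\LL\setminus\omega$, where
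\[
d_W=\exp\Big(-\frac{V-\lambda-\kappa q+W}{2N^2}\Big).
\]
Then, for bounded functions $\alpha$ and $\beta$,
\begin{equation}\label{FK}
\spp_\omega\big[\alpha(x_0)\beta(x_n)e^{-N\int Wd\mu}\big]=N^2e^{N\la\nu,\phi^2\ra}\la\alpha,T_W^n\beta\ra ,
\end{equation}
where on the right $\alpha$ is restricted to $\{|x|\le2N^2\}$ and $\beta$ to $\Lambda$.

\begin{lemma}\label{lem-spec}
There are $\rho,w_0,\eta_1>0$ such that the following holds. If the configuration is $\eta$-good with $\eta\le\eta_1$, if $\|W\|_\infty\le w_0$, and if $|\alpha|,|\beta|\le1$ are continuous, then
\begin{equation}\label{spec}
\la\alpha,T_W^n\beta\ra=a_W\,e^{-N\sE(W)}+O\big(N^Ce^{-2\rho N}\big),\qquad|a_W|\le C .
\end{equation}
We have $a_W\to\int\alpha\phi\int\beta\phi$ when $n\to\infty$ and $\eta,\|W\|_\infty\to0$. Moreover
\begin{equation}\label{eigexp}
-\sE(W)=J+\la D,M_0D\ra-2\la D,(K+H)H^{-1}W\phi\ra+\la W\phi,H^{-1}W\phi\ra+\mathrm{Err},
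\end{equation}
\[
|\mathrm{Err}|\le C\big(\eta^{1/2}+\|W\|_\infty+o(1)\big)\big(\|D\|^2+\|W\|_\infty^2\big)+O(N^{-2}).
\]
Finally, suppose that $\eta\to0$ and $W=i\by\cdot\bV+o(1)$, with $\by$ in a compact subset of $\R^4\setminus\{0\}$. Then $\|T_W^n\|\le e^{-cN}$.
\end{lemma}

\begin{proof}
Let $\kH=H_N-\kappa q$ with Dirichlet condition on $\omega$, so that $G_1=(K+\kH)^{-1}$. By \eqref{opnorm} and Lemma~\ref{lem-green}, $\|G_1-G\|\le C\eta^{1/2}+o(1)$. Let $5\rho$ be the spectral gap of $H$. For small $\eta$, the operator $\kH$ has a simple eigenvalue near $0$, with eigenvector close to $\phi$, and the rest of its spectrum is above $4\rho$. In particular
\begin{equation}\label{formgap}
\la\bar u,\kH u\ra\ge\rho\|u\|^2-C|\la u,\phi\ra|^2 .
\end{equation}
For small $w_0$, the operator $\kH+W$ has a single simple eigenvalue in $\{\mathrm{Re}\,\sE\le3\rho\}$. It is near $0$, and the resolvent is bounded on $\{\mathrm{Re}\,\sE\le3\rho,\ |\sE|\ge\rho\}$.

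\emph{Spectral decomposition.} For $\zeta=e^{-\sE/N^2}$ with $\sE$ bounded,
\begin{equation}\label{conj}
N^2(\zeta-T_W)=d_W\big(\kH+W-\sE+O(N^{-2})\big)d_W,
\end{equation}
where the error is a multiplication operator. This controls the resolvent of $T_W$ at distance $O(N^{-2})$ from $1$. Multiplication by the parity $\varsigma=\pm1$ of the site conjugates $T_W$ to $-T_W$, which gives the same control near $-1$. At the other points with $|\zeta|\ge e^{-2\rho/N^2}$, the resolvent has norm at most $N^2$, because $T_W$ is within $O(N^{-2})$ of a self-adjoint contraction. Cauchy's formula gives
\[
T_W^n=e^{-N\sE(W)}\big(f\otimes f+(-1)^n\varsigma f\otimes\varsigma f\big)+O\big(N^2e^{-2\rho N}\big)
\]
in operator norm. Here $\sE(W)$ is within $O(N^{-2})$ of the eigenvalue of $\kH+W$, and $\|f-\phi\|\le C(\eta^{1/2}+\|W\|_\infty)+o(1)$.

By \eqref{conj}, the function $\tilde f=d_Wf$ solves $(\kH+\widetilde W)\tilde f=0$ for a potential $\widetilde W$ with small supremum norm. Test this equation against the conjugate of $w^2\tilde f$, where $w=e^{\eps\min(|x|,R)}$. We get
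\[
\big\la\overline{w\tilde f},\kH\,w\tilde f\big\ra\le\big(\|\widetilde W\|_\infty+C\eps^2\big)\|w\tilde f\|^2 .
\]
For small $\eps$ we have $|\la w\tilde f,\phi\ra|\le C$, so \eqref{formgap} gives $\|w\tilde f\|\le C$ uniformly in $R$. Hence $f$ is bounded in $L^1$, and $f\to\phi$ in $L^1$ when $n\to\infty$ and $\eta,\|W\|_\infty\to0$. The terms containing $\varsigma$ vanish in this limit. This proves \eqref{spec} and the statements on $a_W$.

\emph{The eigenvalue.} Set
\[
\Xi=(K+\kH+W)^{-1}-G_0,\qquad D^W=K\Xi\phi,\qquad J^W=K\la\phi,D^W\ra .
\]
Since $G_0\phi=\phi/K$, the Schur complement formula for the top eigenvalue of $G_0+\Xi$ gives, up to $O(N^{-2})$,
\[
\frac1{K+\sE(W)}=\frac1K+\frac{J^W}{K^2}+\frac1{K^2}\Big\la D^W_\perp,\Big(\frac1K-G_0\Big)^{-1}D^W_\perp\Big\ra+O\big(\|\Xi\|\,\|D^W\|^2\big),
\]
where $D_\perp^W$ is the projection of $D^W$ on $\phi^\perp$. On $\phi^\perp$ we have $(1/K-G)^{-1}=K+K^2H^{-1}$. Solving for $\sE(W)$ produces the further term $-(J^W)^2/K$, so
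\[
-\sE(W)=J^W+\la D^W,M_0D^W\ra+O\big((\|\Xi\|+o(1))\|D^W\|^2+N^{-2}\big).
\]
The resolvent expansion in $W$ gives
\[
D^W=D-G_1WF+O(\|W\|_\infty^2),\qquad J^W=J-\la F,WF\ra+\la WF,G_1WF\ra+O(\|W\|_\infty^3).
\]
Also $\la F,WF\ra=2\la D,W\phi\ra+O(\|W\|_\infty\|D\|^2+N^{-2})$, because $\int W\phi^2=0$. In the other terms we replace $G_1$ by $G$ and $F$ by $\phi$. Then \eqref{Mid} gives \eqref{eigexp}.

\emph{Imaginary potentials.} The operator $H+i\by\cdot\bV$ has no spectrum in $\{\mathrm{Re}\,\sE\le0\}$. Indeed, its essential spectrum has real part at least $\theta\kappa-\lambda$. An eigenfunction with $\mathrm{Re}\,\sE\le0$ would be a multiple of $\phi$, which would force $\by\cdot\bV$ to be constant. By compactness, $1+G(i\by\cdot\bV-\sE-K)$ has a uniformly bounded inverse for $\mathrm{Re}\,\sE\le2c$ and $\sE$ bounded, for some $c>0$. Now
\[
\kH+W-\sE=(K+\kH)\big(1+G_1(W-\sE-K)\big),
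\]
and $G_1\to G$ in norm. So $\kH+W-\sE$ has a bounded inverse for the same values of $\sE$. We conclude by \eqref{conj} and Cauchy's formula as above.
\end{proof}

We rewrite \eqref{eigexp} by completing the square. Any $W\in\mathcal W$ can be written as $W=\bt\cdot\bV+W'$ with $\la W'\phi,H^{-1}\bV\phi\ra=0$, and then $H^{-1}W'\phi=\Gamma W\phi$. Let $\bt_*=(\Sigma_{ii}^{-1}\la D,w_i\ra)_{i}$, so that $|\bt_*|\le C\|D\|$. We obtain
\begin{equation}\label{square}
\la\nu,\phi^2\ra-\sE(W)=\frac YN+(\bt-\bt_*)\cdot\Sigma(\bt-\bt_*)-2\la D,(K+H)\Gamma W\phi\ra+\la W\phi,\Gamma W\phi\ra+\mathrm{Err}.
\end{equation}

\subsection{Constraining the linear functionals}
Set $c_\Sigma=1/(16\pi^2\sqrt{\det\Sigma})$.

\begin{proposition}\label{prop-llt}
(i) For every $\eps>0$ there is $\eta>0$ such that, for all $\eta$-good configurations and all $\bu\in\R^4$,
\[
\spp_\omega\big[|\bX-\bu|\le1\big]\le C\,e^{\eps|\bu|}\big(1+e^{Y+\eps N\|D\|^2}\big).
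\]
(ii) Consider a sequence of $\eta_n$-good configurations, with $\eta_n\to0$ and with $Y$ and $N\|D\|^2$ bounded. Let $\psi\in C_c(\R^4)$, let $\alpha,\beta$ be bounded and continuous, and let $\delta>0$. Then
\begin{multline*}
\spp_\omega\Big[\psi(\bX)\,\alpha(x_0)\,\beta(x_n)\,e^{i\kF_h}\,\ind_{\kT(\delta)}\Big]\\
=c_\Sigma\int\psi\int\alpha\phi\int\beta\phi\ \exp\Big(Y+2i\sqrt N\la D,(K+H)\Gamma h\phi\ra-\la h\phi,\Gamma h\phi\ra\Big)+o(1).
\end{multline*}
\end{proposition}

\begin{proof}
(i) Let $y_0$ be small. Take an integrable function $\psi_0\ge0$, at least one on the unit ball, whose Fourier transform is supported in $\{|\by|\le y_0\}$. Then
\[
\ind\{|\bX-\bu|\le1\}\le Ce^{-\bt_*\cdot(\bX-\bu)}\,\psi_0(\bX-\bu).
\]
By Fourier inversion and \eqref{FK},
\[
\spp_\omega\big[|\bX-\bu|\le1\big]\le CN^2e^{|\bt_*||\bu|}\,e^{N\la\nu,\phi^2\ra}\int_{|\by|\le y_0}\big|\la1,T^n_{(\bt_*+i\by)\cdot\bV}1\ra\big|\,d\by .
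\]
For $W=(\bt_*+i\by)\cdot\bV$ we have $\Gamma W\phi=0$. If $\eta$ and $y_0$ are small, the real part of \eqref{square} is therefore at most
\[
Y/N+\eps\|D\|^2-c|\by|^2+O(N^{-2}).
\]
Integrating $e^{-cN|\by|^2}$ over $\R^4$ cancels the factor $N^2$. For small $\eta$ we also have $|\bt_*|\le\eps$ and $|\la\nu,\phi^2\ra|\le\rho$. The latter bound makes the remainder in \eqref{spec} negligible.

(ii) First omit $\ind_{\kT(\delta)}$, and suppose that $\psi$ is integrable with a compactly supported Fourier transform. We may assume that $\int h\phi^2=0$. Fourier inversion expresses the left side through \eqref{FK}, with $W=i\by\cdot\bV-ih/\sqrt N$.

Note that $e^{N\la\nu,\phi^2\ra}=e^{o(N)}$. So the region $|\by|\ge y_0$ is negligible, by the last statement of Lemma~\ref{lem-spec}, and so is the remainder in \eqref{spec}. In the region $|\by|\le y_0$, put $\by=\by'/\sqrt N$. By \eqref{square}, the integrand is bounded by $Ce^{-c|\by'|^2}$, and $N\,\mathrm{Err}\to0$ for each fixed $\by'$. The second term of \eqref{square} gives a Gaussian integral with a bounded complex shift, equal to $\pi^2/\sqrt{\det\Sigma}$. With the factor $(2\pi)^{-4}$ from Fourier inversion, this yields the stated formula.

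As usual in local limit theorems, the result extends to $\psi\in C_c(\R^4)$. Indeed, such a $\psi$ can be approximated by functions of the previous class, with an error dominated by a nonnegative function of the same class with small integral.

It remains to show that $\spp_\omega[\kT(\delta)^c]\to0$. There are $\delta'>0$ and finitely many smooth functions $h'$, bounded with their derivatives and with $\int h'\phi^2=0$, such that on $\kT(\delta)^c$ one of them satisfies $\int h'd\mu\ge\delta'$. Apply \eqref{FK}, \eqref{spec} and \eqref{eigexp} to $W=-th'$, with $t>0$ small. This gives
\[
\spp_\omega\Big[\int h'd\mu\ge\delta'\Big]\le\exp\big(N(Ct^2-t\delta'+o(1))\big),
\]
which tends to zero for small $t$.
\end{proof}

\section{Proof of Theorems \ref{theo-exact}, \ref{theo-law} and \ref{theo-clt}}\label{sec-main}

For a path and a center $z$, define the nonlinear part of the range by
\[
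\Phi=\frac{\theta\,(|\kR_n|-bn)}{N^2}-X_0,\qquad\text{so that}\quad\kA_n=\{X_0+\Phi\le0\}.
\]
For a functional $\Psi$ of the path and the center, set
\begin{equation}\label{defm}
\sm_n[\Psi]=N^2\int_{\R^3}\E\big[e^{IN-X_0}\,\Psi;\ \kT_z(\delta)\big]\,dz .
\end{equation}
Let $\eps_0=(s_0-1)/2$, which is less than $1/2$, and let
\[
\mathcal Z(s)=\exp\Big(s\int B^2\gamma\Big)\prod_i\frac{e^{-sk_i}}{\sqrt{1-2sk_i}}\,.
\]

\begin{proposition}\label{prop-m}
For every small enough $\delta$, all $s\in[1/2,s_0]$ and all $\bu\in\R^4$,
\begin{equation}\label{mbound}
\sm_n\big[e^{-s\Phi};\ |\bX-\bu|\le1\big]\le Ce^{\eps_0|\bu|}.
\end{equation}
Moreover, for $\psi,\alpha,\beta$ as in Proposition~\ref{prop-llt}(ii),
\begin{equation}\label{mlimit}
\sm_n\Big[e^{-s\Phi}\psi(\bX)\alpha(x_0)\beta(x_n)e^{i\kF_h}\Big]\ \longrightarrow\ c_\Sigma\,\mathcal Z(s)\int\psi\int\alpha\phi\int\beta\phi\ e^{-\la h\phi,\Gamma_sh\phi\ra}.
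\end{equation}
\end{proposition}

\begin{proof}
Poisson traps with intensity $Ns\theta\ind_\Lambda\,dx$ avoid the path with probability $\exp(-s\theta|\kR_n|/N^2)$. The density of their law with respect to $\mathbf P$ is
\[
\exp\Big(\kappa\sum_{x\in\omega}\phi(x)^2-N\int_\Lambda(s\theta-q)\Big)=\exp\Big(N\la\nu,\phi^2\ra+sN\bar V-s\theta bN+O(1/N)\Big),
\]
where the error is deterministic. Here we used $\int(1-e^{-\kappa\phi^2})=b$. Consequently
\[
e^{-s\Phi}=\big(1+O(1/N)\big)\,e^{sN\int Vd\mu}\ \mathbf E\big[e^{N\la\nu,\phi^2\ra};\ x_0,\dots,x_n\notin\omega\big].
\]
By \eqref{lambda}, $e^{IN-X_0}=e^{-N\int(V-\lambda)d\mu}$. So, up to a factor $1+O(1/N)$, the quantity $\sm_n[e^{-s\Phi}\Psi]$ is the average over the offset of
\begin{equation}\label{rep}
\mathbf E\,\spp_\omega\big[\Psi\,\ind_{\kT(\delta)}\big].
\end{equation}

In the joint measure \eqref{rep}, given the path, the traps are Poisson with $p=s\theta v\ind_\Lambda$, where $v$ is as in Lemma~\ref{lem-vacant}. Fix $\eps\le\min(\eps_0,c_0/p_0)$. Choose $\eta\le\eta_0$ from Proposition~\ref{prop-llt}(i), and then $\varrho$ from Lemma~\ref{lem-good}. Finally choose $\delta$ from Lemma~\ref{lem-vacant}, with $R$ large.

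Since $|X_0|+|\Phi|\le CN$, the paths in $\kT(\delta)$ for which $p$ violates the assumption of Lemma~\ref{lem-good} contribute $O(e^{-N})$. For each of the other paths, the traps are $\eta$-good with conditional probability at least $1-e^{-cN}$. We may therefore restrict \eqref{rep} to $\eta$-good configurations. For bounded $\Psi$, the error is $O(e^{-N})$ plus $o(1)$ times the restricted expression with $|\Psi|$ in place of $\Psi$.

Now \eqref{mbound} follows from Proposition~\ref{prop-llt}(i) and \eqref{expmom}. The same two results show that $\spp_\omega[|\psi(\bX)|]\,\ind\{\eta\text{-good}\}$ is bounded in $L^{p_0}(\mathbf P)$, hence uniformly integrable. By Lemma~\ref{lem-good}, the configuration is $\eta_n$-good with $\mathbf P$-probability tending to one, for some $\eta_n\to0$. Propositions~\ref{prop-traps} and \ref{prop-llt}(ii) then show that the left side of \eqref{mlimit} converges to
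\[
c_\Sigma\int\psi\int\alpha\phi\int\beta\phi\ \ \E\exp\Big(Y_\infty-2i\sqrt s\,\la\xi,B\Gamma h\phi\ra-\la h\phi,\Gamma h\phi\ra\Big).
\]
We have $\E e^{Y_\infty}=\mathcal Z(s)$. Under the law tilted by $e^{Y_\infty}$, the noise $\xi$ has covariance $(1-2s\kK)^{-1}$. Formula \eqref{Gammas} gives \eqref{mlimit}.
\end{proof}

\paragraph{The hard constraint.}
The limit \eqref{mlimit} holds for all $s$ in a neighborhood of $1$. By the continuity theorem for Laplace and Fourier transforms, the image of the measure $e^{-\Phi}\sm_n$ under $(\bX,x_0,x_n,(\Phi,\kF_h))$ converges to
\begin{equation}\label{product}
c_\Sigma\,\mathcal Z(1)\Big(\int\phi\Big)^2\ \mathrm{Leb}_{\R^4}\otimes\bar\phi\otimes\bar\phi\otimes\pi_h .
\end{equation}
The convergence is against bounded continuous functions which vanish for large $|\bX|$. Here $\pi_h$ is a probability measure on $\R^2$, whose second marginal is centered Gaussian with variance $2\la h\phi,\Gamma_1h\phi\ra$.

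Fix a continuous probability density $\chi$ supported in the unit ball of $\R^3$. Consider the measure
\[
\sm_n^*=e^{X_0}\,\ind_{\kA_n}\,\chi(X')\,\sm_n=e^{X_0+\Phi}\,\ind\{X_0+\Phi\le0\}\,\chi(X')\ e^{-\Phi}\sm_n .
\]
For every $s\ge0$ we have $e^{X_0}\ind_{\kA_n}\le e^{(1-s)X_0}e^{-s\Phi}$. We use this with $s=s_0$ when $X_0>0$, and with $s=1/2$ when $X_0\le0$. Summing \eqref{mbound} over unit balls gives
\begin{equation}\label{tightX}
\sm_n^*\big[|X_0|\ge u\big]\le Ce^{-cu}.
\end{equation}
So we can pass to the limit using \eqref{product}, in which the set $\{X_0+\Phi=0\}$ has measure zero. Lebesgue measure is invariant under $X_0\mapsto X_0+\Phi$, and $\int_{-\infty}^0e^udu=1$. It follows that
\begin{equation}\label{mass}
\sm_n^*[1]\ \longrightarrow\ c_\Sigma\,\mathcal Z(1)\Big(\int\phi\Big)^2 .
\end{equation}
Moreover, under the normalized measure $\sm_n^*$, the variables $x_0$, $x_n$, $-(X_0+\Phi)$ and $\kF_h$ are asymptotically independent. The first two have limit density $\bar\phi$, the third is a standard exponential in the limit, and the fourth has the Gaussian limit above.

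\paragraph{Integrating out the center.}
For a fixed path, view $X_0$ as a function of $z$. Then $X'=-\nabla X_0$, and $z_n$ minimizes $X_0$. The function $z\mapsto\int V(x-z)\phi(x)^2dx$ is radial and strictly increasing, with Hessian $A\,\mathrm{Id}$ at the origin. The set of $z$ for which $\kT_z(\delta)$ holds has diameter $O(\delta)$, and near this set the Hessian of $X_0$ equals $N(A\,\mathrm{Id}+O(\delta))$. For small $\delta$, a change of variables shows that
\[
\mathcal N=(AN)^3\int\chi\big(X'(z)\big)\,\ind_{\kT_z(\delta)}\,dz
\]
is bounded, uniformly over all paths.

By Lemma~\ref{lem-tube}, there is a sequence $\delta_n\to0$ such that $\kT_*=\bigcup_z\kT_z(\delta_n)$ satisfies $Q_n[\kT_*]\to1$. On $\kT_*$, the minimizer $z_n$ is unique, and $\kT_{z_n}(C\delta_n)$ holds. Only points $z$ within $C/N$ of $z_n$ contribute to $\mathcal N$, and $\mathcal N=1+o(1)$ uniformly. We also have on $\kT_*$
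\begin{equation}\label{quad}
c\,N\min(1,|z-z_n|^2)\le X_0(z)-X_0(z_n)\le CN|z-z_n|^2\qquad\text{for all }z .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theo-exact}]
By the above and \eqref{defm},
\[
\big(1+o(1)\big)\,\pp[\kA_n]=\E[\mathcal N;\kA_n]=A^3\,N\,e^{-IN}\,\sm_n^*[1].
\]
We insert \eqref{mass} and $\det\Sigma=\sigma^2A^3/8$, and obtain the constant \eqref{const}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo-clt}]
Under the normalized measure $\sm_n^*$, the path has law $\mathcal N\,Q_n/Q_n[\mathcal N]$, which is within $o(1)$ of $Q_n$ in total variation. With probability tending to one we have $|z-z_n|\le C/N$. Replacing $z$ by $z_n$ then changes $x_0$, $x_n$, $X_0$ and $\kF_h$ by $o(1)$. Finally $x_0=-z$, the density $\bar\phi$ is even, and $-(X_0+\Phi)=\theta(bn-|\kR_n|)/n^{2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo-law}]
By \eqref{VN} and \eqref{lambda}, uniformly in the path and in $z$,
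\[
\frac{d\widetilde\pp_{n,z}}{d\pp}=\frac{\phi(x_n)}{\phi(x_0)}\prod_{k<n}\frac{\phi(x_k)}{P\phi(x_k)}=\big(1+O(1/N)\big)\,\frac{\phi(x_n)}{\phi(x_0)}\,e^{IN-X_0(z)}.
\]
Since $\phi(x_0)=\phi(z)$, we get
\[
\frac{d\widetilde\pp_n}{d\pp}=\big(1+O(1/N)\big)\,e^{IN}\int\bar\phi(S_n/N-z)\,e^{-X_0(z)}\,dz .
\]
Under $Q_n$, the variables $X_0(z_n)$ and $S_n/N-z_n$ are tight, by \eqref{tightX} and the previous proof. When both are bounded and $\kT_*$ holds, \eqref{quad} shows that the integral lies between two positive multiples of $N^{-3/2}$. On $\kA_n$, Theorem~\ref{theo-exact} gives $dQ_n/d\pp\sim e^{IN}/(C(b)N)$. The ratio of the two densities is therefore of exact order $N^{1/2}=n^{1/6}$.
\end{proof}

\section{Proof of Theorem \ref{theo-poly}}\label{sec-poly}

The function $I$ is continuous on $(0,\kappa)$ and tends to infinity at $0$ \cite[Theorem 3]{BBH}. For any $\phi$ admissible in \eqref{rate}, the Gagliardo--Nirenberg inequality gives
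\[
\kappa-b\le\frac{\kappa^2}2\int\phi^4\le C\|\nabla\phi\|^3,
\]
so $I(b)\ge c(\kappa-b)^{2/3}$. Hence the infimum defining $\beta_c$ is positive, and is attained at some $b_c\in(0,\kappa)$.

Set $U_n=(\E|\kR_n|-|\kR_n|)/N^2$, so that $Z_n(\beta)=\E[e^{\beta U_n}]$. We have $\E|\kR_n|=\kappa n+O(\sqrt n)$ \cite{DE}, and $\mathrm{Var}\,|\kR_n|=O(n\log n)$ \cite{JP}. In particular $U_n\to0$ in probability. We use the known bound for smaller deviations (\cite[Theorem 8.5.3]{Chen} and \cite{AS21}): there are $c,\eps_1>0$ such that
\[
\pp\big[|\kR_n|-\E|\kR_n|\le-\zeta\big]\le\exp\big(-c(\zeta^2/n)^{1/3}\big)\qquad\text{for }n^{2/3}\le\zeta\le\eps_1n .
\]
Given $\beta$, it implies that for small $\eps$ we have $\pp[U_n\ge u]\le e^{-(\beta+1)u}$ whenever $1\le u\le\eps N$. By uniform integrability,
\begin{equation}\label{diffusive}
e^{\beta U_n}\,\ind\{U_n\le\eps N\}\longrightarrow1\qquad\text{in }L^1(\pp).
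\end{equation}

Suppose that $\beta<\beta_c$. Then $\beta(\kappa-b)-I(b)\le-(\beta_c-\beta)(\kappa-b)$ for all $b$. Cutting the values of $|\kR_n|/n$ into finitely many short intervals and applying \eqref{ldp}, we get $\E[e^{\beta U_n};U_n>\eps N]\to0$. Thus $e^{\beta U_n}\to1$ in $L^1$, which is the first statement.

Suppose now that $\beta\ge\beta_c$. Theorem~\ref{theo-exact} at $b=b_c$ gives
\[
Z_n(\beta)\ge e^{\beta_c(\kappa-b_c)N-o(1)}\ \pp\big[|\kR_n|\le b_cn\big]=\big(C(b_c)+o(1)\big)N .
\]
Together with \eqref{diffusive}, this shows that $\Q_n^\beta[U_n\le\eps N]=O(1/N)$, and the second statement follows.\hfill$\square$

\end{document}
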